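\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{ques}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Conf}{Conf}

\title[Existence of Lefschetz pencils and fibrations]{Existence of Lefschetz pencils and fibrations with four-dimensional fibers}
\author{Claude}
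\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the existence problem for smooth Lefschetz pencils on closed oriented $6$-manifolds: a pencil with at least one critical point and fibers dual to a class $h$ exists if and only if $h$ has infinite order. The fundamental group is arbitrary and no almost complex structure is assumed. For Lefschetz fibrations over $S^2$ we prove: (1) A map to $S^2$ is homotopic to a Lefschetz fibration with a section if and only if it is onto on $\pi_2$. Hence every closed oriented $6$-manifold is a Lefschetz fibration after one blow-up. (2) Up to connected sum with copies of $S^3\times S^3$, the total spaces of Lefschetz fibrations with a critical point are the manifolds with a non-zero class of square zero in $H^2(-;\Q)$. The proofs rest on a generation theorem for Dehn twists on $(-2)$--spheres and on a cancellation procedure that uses families of circles in the fibers.
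\end{abstract}

\maketitle

\section{Introduction}

A closed oriented $4$-manifold carries a Lefschetz pencil exactly when it is symplectic \cite{D1,GS}. One direction survives in dimension six, since Donaldson's pencils exist on all closed symplectic manifolds. The fibers are now $4$-manifolds, and the monodromy around a critical value is the Dehn twist $\tau_S$ on a $(-2)$--sphere, that is, an embedded sphere with $S\cdot S=-2$. The known converse requires symplectic fibers and symplectic monodromy \cite{Go}. The existence of a merely smooth pencil, in the sense of \cite{D2}, could therefore be a serious restriction on a $6$-manifold, and so an obstruction to symplectic structures.

Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM} recently showed that Seiberg--Witten theory does constrain smooth Lefschetz fibrations in this dimension. As motivation they raise the fibration case of the following problem, which they describe as apparently hard \cite[\S1.3]{KLMM}.

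\begin{ques}\label{ques}
Which closed oriented $6$-manifolds admit a smooth Lefschetz pencil, or a smooth Lefschetz fibration?
\end{ques}

This article shows that existence is governed by elementary algebraic topology.

\subsection{Lefschetz pencils}

A \emph{smooth Lefschetz fibration} is a map from an oriented $6$-manifold onto an oriented surface whose critical points have distinct values and the form $z_1^2+z_2^2+z_3^2$ in oriented charts. A \emph{smooth Lefschetz pencil} on $M$ is a non-empty closed surface $B\subset M$, the base locus, with a map $M\setminus B\to\CP^1$ that has critical points of this kind and equals $[z_1:z_2]$ in oriented charts in which $B=\{z_1=z_2=0\}$. The closures of its regular fibers are closed oriented $4$-manifolds.

\begin{thm}\label{thm:pencil}
Let $M$ be a closed connected oriented smooth $6$-manifold and $h\in H^2(M;\Z)$. Then $M$ has a smooth Lefschetz pencil with at least one critical point and fibers Poincar\'e dual to $h$ if and only if $h$ has infinite order. In particular, $M$ has a pencil with a critical point if and only if $b_2(M)>0$.
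\end{thm}

So the existence of smooth pencils gives no obstruction to symplectic structures in dimension six beyond $b_2>0$. Unlike in Donaldson's theorem, one need not pass to a large multiple of $h$. The base locus we produce may be disconnected; see Remark~\ref{rem:control}.

\subsection{Lefschetz fibrations}

\begin{thm}\label{thm:section}
Let $E$ be a closed connected oriented smooth $6$-manifold. A map $r:E\to S^2$ is homotopic to a smooth Lefschetz fibration with a section if and only if it is surjective on $\pi_2$.
\end{thm}

In dimension four, the manifolds that become Lefschetz fibrations with a section after blowing up are the symplectic ones. In dimension six the condition disappears.

\begin{corollary}\label{cor:blowup}
For every closed connected oriented $6$-manifold $M$, the blow-up of $M$ along an unknotted $2$-sphere admits a smooth Lefschetz fibration over $S^2$ with a section. So does $M\#(S^2\times S^4)$.
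\end{corollary}

When no section is required we obtain a stable characterization.

\begin{thm}\label{thm:stable}
For a closed connected oriented smooth $6$-manifold $E$ the following are equivalent:
\begin{itemize}
\item There is a non-zero $x\in H^2(E;\Q)$ with $x^2=0$.
\item For some $k\ge0$, equivalently for all large $k$, the manifold $E\#k(S^3\times S^3)$ admits a smooth Lefschetz fibration over $S^2$ with at least one critical point.
\end{itemize}
\end{thm}

We do not know whether one can always take $k=0$ here. Fiber bundles, pencils without critical points and bases of positive genus are also not classified in this article.

\begin{remark}
The congruence of \cite[Theorem 3]{KLMM} applies to fibers with $b^+\equiv3 \bmod 4$ and an odd Seiberg--Witten invariant. Our fibers have $S^2\times S^2$ summands, so they never satisfy these hypotheses. Theorem~\ref{thm:section} shows that, for fibrations with a section, gauge theory can restrict which fibers occur but not whether a fibration exists.
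\end{remark}

\begin{remark}
Earlier existence theorems outside the symplectic category change the notion of fibration. In dimension four one allows folds \cite{ADK} or critical points of both orientations \cite{EF}. In higher dimensions the closest result we know is Breen's \cite{Br}: a stably almost complex manifold is a union of two Weinstein Lefschetz fibrations over the disk, whose fibers have boundary. Other isolated singularities are studied in \cite{FP}. Our theorems are similar in spirit to the existence of open books in high dimensions \cite{Qu}.
\end{remark}

\subsection{Outline and Comments}

We first show that, after adding $S^2\times S^2$ summands to a $4$-manifold, every commutator in a suitable mapping class group is a product of Dehn twists (Proposition~\ref{prop:commutator}). A theorem of Galatius and Randal-Williams \cite{GRW} replaces a $6$-manifold with fibered boundary, up to bordism, by a fiber bundle over a surface of high genus. The commutator statement lets us trade the genus for critical points. Kreck's modified surgery \cite{Kr} then gives a Lefschetz fibration on $E\#k(S^3\times S^3)$, because surgery on a $(-2)$--sphere in a fiber just creates two critical points.

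It remains to remove the summands $S^3\times S^3$. For each one we find a $3$-manifold that meets every fiber in an embedded circle and is algebraically dual to one of the two $3$-spheres. Surgery along it respects the fibration, or adds a sphere to the base locus of the pencil, and cancels the summand.

Section~\ref{sec:basic} contains preliminaries and the necessity of our conditions. Section~\ref{sec:twists} treats products of Dehn twists, Section~\ref{sec:stable} the stable existence theorem, and Section~\ref{sec:circles} the cancellation. The main theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} gives examples.

\section{Lefschetz fibrations and surgery}\label{sec:basic}

Manifolds are smooth, compact and oriented. A map is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and onto on $\pi_n$. We write $\lambda$ for equivariant intersection numbers, $S^2=D\cup D_\infty$ for a splitting into disks, and $u$ for the generator of $H^2(S^2;\Z)$.

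The fibers of a Lefschetz fibration may have boundary, near which the map is required to be a fiber bundle. Thus a pencil restricts to a Lefschetz fibration on the exterior of its base locus. A $(-2)$--sphere $S\subset X$ is \emph{unimodular} if $\lambda(y,S)=1$ for some $y\in\pi_2X$. A Lefschetz fibration is unimodular if all its vanishing cycles are.

\subsection{The homotopy fiber}

Let $p:E\to S^2$ be a Lefschetz fibration with $E$ connected and all critical values in $D$. Let $X$ be a regular fiber, $W=p^{-1}(D)$, and $F$ the homotopy fiber of $p$. Up to homotopy, $W$ is obtained from $X$ by attaching $3$-cells $\Delta_i$, the thimbles, along the vanishing cycles $S_i$ \cite{Ka}. In particular $X$ is connected.

\begin{lemma}\label{lem:fiber}
\begin{enumerate}
\item We have $\pi_1F=\pi_1X$, the module $\pi_2F$ is the quotient of $\pi_2X$ by the vanishing cycles, and $\pi_3W\to\pi_3F$ is onto.
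\item The map $\pi_1X\to\pi_1E$ is onto. Its kernel is generated by the central element $t$ that is the image of the generator under $\pi_2S^2\to\pi_1F$.
\item If $p$ is onto on $\pi_2$, then it has a smooth section.
\end{enumerate}
\end{lemma}

\begin{proof}
Model $\Omega S^2$ by the free monoid $J$ on the pointed circle \cite{Ja}. The path fibration of $S^2$ has clutching map the multiplication $S^1\times J\to J$. Since $E=W\cup(X\times D_\infty)$, the space $F$ is the pushout of
\[
W\times J\longleftarrow X\times S^1\times J\longrightarrow X\times J .
\]
Filter it by word length in $W\times J$. The bottom stage is $W$, and the $n$th stage adds the products of the $\Delta_i$ with the $n$-cell of $J$. So $F$ is $W$ with cells of dimension at least $4$ attached. This gives (1), and (2) follows from the homotopy sequence.

For (3), choose a section over $D$, which is possible as the fibers are connected. Its boundary projects to a loop in $X$ that is null-homotopic in $E$. Since $t=1$, this loop is null-homotopic in $X$, so the section extends over $D_\infty$.
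\end{proof}

\subsection{The obstruction}

The next argument is a relative of Gottlieb's theorem on central elements and Euler characteristics \cite{Gt}.

\begin{proposition}\label{prop:obstruction}
If $p$ has a critical point, then $p^*u\in H^2(E;\Z)$ has infinite order.
\end{proposition}

\begin{proof}
In the exact sequence $H_2(E)\to H_2(E,W)=\Z\to H_1(W)$, the first map is evaluation of $p^*u$. Suppose $p^*u$ is torsion. Then the circle $\{\mathrm{pt}\}\times\partial D_\infty$ has infinite order in $H_1(W)$. Choose a character $\phi:H_1(W)\to U(1)$ whose value $\zeta$ on this circle is not a root of unity.

The groups $H_2(p^{-1}(b);\C_\phi)$ form a local system over the regular values in $D$. Its monodromy along $\partial D$ is the scalar $\zeta^{\pm1}$, because $p^{-1}(\partial D)=X\times S^1$. It is also a product of Picard--Lefschetz reflections, so its determinant is $\pm1$. Hence $H_2(X;\C_\phi)=0$. But a vanishing cycle gives a class of self-intersection $-2$ in this group.
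\end{proof}

\subsection{Surgery on $(-2)$--spheres}

In a $6$-manifold, homotopies of links of $2$-spheres can be deformed to isotopies. Framings of such spheres are unique, since $\pi_2SO(4)=0$.

\begin{lemma}\label{lem:pair}
Let $S$ be a $(-2)$--sphere in the regular fiber over $b$. The result of surgery on $S\subset E$ carries a Lefschetz fibration with the same fiber and two additional critical points, both with vanishing cycle $S$. It agrees with $p$ away from $S$, and the two maps extend over the trace of the surgery by sending the handle into a small disk around $b$.
\end{lemma}

\begin{proof}
A small resolution of $\{z_1^2+z_2^2+z_3^2=w^2\}$ is a smooth fiber bundle over the $w$-plane with fiber $T^*S^2$ \cite{At}. After truncation it is thus a model for $p$ near $S$, with $S$ the exceptional curve. Replace it by the smoothing $\{z_1^2+z_2^2+z_3^2=w^2-\epsilon\}$, which is fiberwise diffeomorphic to it near the boundary. This replacement is the conifold transition, that is, surgery on $S$; see \cite{STY}. On the smoothing, $w$ has two Lefschetz critical points with vanishing cycle the zero section.
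\end{proof}

A \emph{stabilization} of a $4$-manifold is a surgery on the boundary of an embedded disk, framed by that disk. It adds a summand $S^2\times S^2$, whose factors we call $P$ and $Q$. For surfaces, $\#$ denotes tubing along an arc. We will use the Norman trick \cite{No}: if a framed sphere $P$ meets a surface once, then any other intersection with that surface can be removed by tubing into a parallel copy of $P$.

\begin{lemma}\label{lem:norman}
Let $a$ be an immersed sphere in a $4$-manifold with $w_2(a)=0$. After one stabilization, $a$ can be turned into a unimodular $(-2)$--sphere by adding kinks and tubing with copies of $P$ and $Q$.
\end{lemma}

\begin{proof}
Add kinks until the normal Euler number is $-2$, and tube with $Q$. Remove the double points by the Norman trick with $P$. A further copy of $P$ meets the result once.
\end{proof}

\section{Products of Dehn twists after stabilization}\label{sec:twists}

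\subsection{Tangential structures and fillings}

Fix a fibration $\cB\to BSO$ with $\cB$ connected, whose fiber $\Phi$ has $\pi_i\Phi=0$ for $i\ge3$. A \emph{$\cB$-structure} on a manifold is a lift of its stable tangent bundle. A sphere in a $\cB$-manifold is \emph{$\cB$-null} if it is null-homotopic in $\cB$. A stabilization takes place in a ball and inherits a $\cB$-structure from its trace. Both $P$ and $Q$ are $\cB$-null.

Let $X$ be a connected $4$-manifold with non-empty boundary and with a $\cB$-structure $\ell:X\to\cB$ that is $2$-connected. Let $X_k$ be its $k$-fold stabilization near a chosen boundary component. Let $\cN_k$ be the component containing $X_k$ of the moduli space of $\cB$-manifolds with fixed boundary. An element of $\pi_1\cN_k$ is represented by a diffeomorphism $\varphi$ of $X_k$ and a path of structures from $\ell$ to $\varphi^*\ell$, both trivial near the boundary. It is \emph{supported} in a subset if both are trivial outside it. Set
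\[
\cN=\operatorname*{hocolim}_k\cN_k,\qquad G=\pi_1\cN .
\]
Let $\theta$ be the pull-back of $\cB\to BSO$ to $BSO(4)$, and let $MT\theta$ be the Thom spectrum of the negative of its tautological rank $4$ bundle.

\begin{theorem}[{\cite[Theorem 1.5]{GRW}, in dimension $4$}]\label{thm:GRW}
The Pontryagin--Thom map $\alpha:\cN\to\Omega^\infty MT\theta$ has acyclic homotopy fiber over the component that it hits.
\end{theorem}

\begin{definition}
A \emph{filling} of a loop in $\cN_k$ is a $6$-dimensional $\cB$-manifold $W$ whose boundary is the union of the mapping torus with $\partial X\times D$. It is \emph{formal} if the vertical tangent bundle of $\partial W$ extends to a rank $4$ bundle on $W$, together with its stable isomorphism to $TW$. It is \emph{Lefschetz} if the projection extends to a unimodular Lefschetz fibration $W\to D$. Let $H\subset G$ consist of the classes that have a Lefschetz filling for some $k$.
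\end{definition}

Fillings can be stabilized fiberwise along $\partial X\times D$. The set $H$ is closed under conjugation, and fiber sum shows that it is closed under products. It is also closed under inverses. Indeed, complex conjugation reverses the orientations of both $\C^3$ and $\C$, so a Lefschetz fibration remains one when the orientations of total space and base are both reversed. Thus $H$ is a normal subgroup.

Let $S$ be a $\cB$-null unimodular $(-2)$--sphere. The Lefschetz fibration with the single vanishing cycle $S$ is $X_k\times D$ with a $3$-handle attached along $S$. The $\cB$-structure extends over this handle, because $\pi_2\Phi\to\pi_2\cB$ is injective. So $\tau_S$ underlies an element of $H$ supported near $S$. We call these twists \emph{admissible}.

\begin{proposition}\label{prop:commutator}
$[G,G]\subset H$.
\end{proposition}

We will use admissible twists to give any two elements disjoint supports.

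\subsection{Moving disks}

\begin{lemma}\label{lem:disks}
Let $C_0,C_1$ be properly embedded disks in a connected $4$-dimensional $\cB$-manifold, equal near their boundary and inducing the same framing on it. Suppose that the complement of each maps $2$-connectedly to $\cB$, and that the sphere $C_0\cup-C_1$ is $\cB$-null. Then, after stabilization, a product of admissible twists takes $C_1$ to $C_0$ up to isotopy rel boundary.
\end{lemma}

\begin{proof}
Write $\sim$ for the equivalence relation in the conclusion. A \emph{twisting sphere} for a disk $C$ is a $\cB$-null $(-2)$--sphere that meets $C$ transversely in one point.

Each $C_i$ has a twisting sphere $S_i$ after stabilization. Indeed, its meridian is null-homotopic in $\cB$, hence in the complement of $C_i$, so some immersed sphere meets $C_i$ once. Make it $\cB$-null by adding a class from $\pi_2$ of the complement, and apply Lemma~\ref{lem:norman}.

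\smallskip
\emph{Claim: let $S$ be a twisting sphere for $C$, and let $R$ be an embedded $\cB$-null sphere of square zero disjoint from $C\cup S$. Then $C\#R\sim C$, for any tube.}
\smallskip

After tubing $S$ with a factor of a new summand, both $S$ and $S\#R$ are unimodular. The disk $\tau_S(C)$ is obtained by resolving the intersection point of $C\cup S$ \cite[Appendix]{Se}. In $\tau_S(C\#R)=\tau_S(C)\#R$, slide the foot of the tube onto the part that comes from $S$. The core of the tube misses $C\cup S$ by general position. The result is the resolution of $C\cup(S\#R)$, which is $\tau_{S\#R}(C)$. This proves the claim.

Now add two more summands, with factors $P,Q$ and $P',Q'$. Replace $C_0$ by $C_0\#Q$, as the claim allows, and replace $S_0$ by $S_0\#Q'$. Then $P$ meets $C_0$ once, $P'$ meets $S_0$ once, and otherwise $P$ and $P'$ miss $C_0,C_1,S_0,S_1$. Use the framing to push $\partial C_1$ off $\partial C_0$. By the Norman trick, tubing $C_1$ with copies of $P$ and $P'$ makes it disjoint from $C_0\cup S_0$. By the claim, applied with $S_1$, this does not change its equivalence class.

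Let $C_0'$ be a nearby parallel copy of $C_0$. Join $C_1$ to $-C_0'$ by an annulus near the boundary. This gives an embedded $\cB$-null sphere of square zero that misses $C_0$ and meets $S_0$ once. Remove that point by tubing into a copy of $P'$, and call the result $R$. The claim gives $C_0\sim C_0\#R$, where we use a short tube from $C_0$ to $C_0'$. These two parallel disks now cancel by an isotopy, so $C_0\#R$ is isotopic to $C_1\#P'$. Finally $C_1\#P'\sim C_1$ by the claim.
\end{proof}

\begin{lemma}\label{lem:support}
Let $Y\subset X_k$ be built from a boundary collar by attaching handles of index at most $2$, and suppose that its complement maps $2$-connectedly to $\cB$. Then every $g\in\pi_1\cN_k$ is congruent modulo $H$ to an element supported in a stabilization of the complement of $Y$.
\end{lemma}

\begin{proof}
We may assume that $g$ is trivial near the collar, and we place new summands just outside the collar. We make $g$ trivial on one handle at a time. Let $X'$ be the complement of the collar and the handles already treated. It is obtained from the complement of $Y$ by attaching handles of index at least $2$, so $X'\to\cB$ is $2$-connected.

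Consider a handle of index $0$ or $1$. Its embeddings in $X'$ rel the attaching region, each with a path from the induced structure to a fixed one, form a connected space. Indeed, by general position the components correspond to homotopy classes of lifts of a point, or of an arc rel endpoints, along the $2$-connected map $X'\to\cB$. So $g$ can be deformed to be trivial on this handle.

Consider a $2$-handle with core $C_0$, and put $C_1=\varphi(C_0)$, where $\varphi$ underlies $g$. The path of structures shows that $C_0\cup-C_1$ is $\cB$-null and that the complement of $C_1$ maps $2$-connectedly to $\cB$. By Lemma~\ref{lem:disks} we may multiply $g$ by an element of $H$ so that $\varphi(C_0)=C_0$. By Smale's theorem and $\pi_2SO(2)=0$, we may then assume that $\varphi$ is the identity on the handle. The path of structures restricts to a loop on the handle, which is trivial since $\pi_3\Phi=0$.
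\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:commutator}]
Build $X$ from a boundary collar without $0$-handles. Let $Y_1$ be the union of the collar and the $1$-handles. Its complement $U_1$ is a handlebody with handles of index at most $2$, and $U_1\to\cB$ is $2$-connected by general position.

Push the attaching circles of the $2$-handles of $X$ into the interior of $Y_1$ and surger them. They bound the cores, so these surgeries are stabilizations. They turn $Y_1$ into a copy $Y$ of the union of $Y_1$ with the $2$-handles, with further $2$-handles attached along the meridians of the attaching circles. Each core in $Y$ forms a $\cB$-null sphere with the original core, so $Y\to\cB$ is $2$-connected. The complement $U$ of $Y$ is $U_1$ with $2$-handles attached. Therefore $X_k=Y\cup U$ for all large $k$, where both pieces have handles of index at most $2$ and map $2$-connectedly to $\cB$.

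Let $g_1,g_2\in\pi_1\cN_k$. By Lemma~\ref{lem:support}, $g_1$ is congruent to an element supported in a stabilization $U'$ of $U$. Apply the lemma again, to the union of $U'$ and a thin collar. It shows that $g_2$ is congruent to an element supported outside $U'$. So $g_1$ and $g_2$ commute in $G/H$.
\end{proof}

\subsection{Trading genus for critical points}

\begin{proposition}\label{prop:filling}
Let $W$ be a formal filling of a loop $\gamma$. For all large $k$, the $k$-fold stabilization $W_k$ is $\cB$-bordant rel boundary to a Lefschetz filling.
\end{proposition}

\begin{proof}
Extend the projection of $\partial W$ to a map $W\to D$. Since $W$ is formal, the Pontryagin--Thom construction gives a null-homotopy of $\alpha\circ\gamma$. This is a lift of $\gamma$ to the homotopy fiber $\mathcal A$ of $\alpha$. By Theorem~\ref{thm:GRW}, the lift bounds a map $\Sigma\to\mathcal A$ from a connected oriented surface. Projecting to $\cN$ gives a bundle $W'\to\Sigma$ whose fiber is a stabilization of $X$.

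Write $\Sigma\cup D=\partial N$ for a standard handlebody $N\subset\R^3$, framed by $\R^3$. The map $\Sigma\cup D\to\Omega^\infty MT\theta$ is null-homotopic, so it extends over $N$. The extension gives a $\cB$-bordism from $W_k$ to $W'$ that equals $\partial X\times N$ along the boundaries of the fibers.

Choose disjoint curves on $\Sigma$ that bound disks outside $N$, so that adding the corresponding $2$-handles turns $N$ into a ball. The monodromy of $W'$ along each curve comes from the perfect group $\pi_1\mathcal A$. By Proposition~\ref{prop:commutator} it has a Lefschetz filling $L$, after increasing $k$. Attach $L\times[0,1]$ over each of these $2$-handles. The new end of the bordism is $W'$, cut along the mapping tori and capped off with the $L$ and their reverses. It is a Lefschetz filling over a disk.
\end{proof}

\section{Existence up to $S^3\times S^3$}\label{sec:stable}

We treat two kinds of maps $r:E\to S^2$ together, with $E$ connected.
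\begin{itemize}
\item[(F)] $E$ is closed and $r$ is arbitrary.
\item[(P)] Two sections $s_0,s_1$ of a complex line bundle over a closed $6$-manifold $M$ vanish together transversely along a non-empty surface $B$. The manifold $E$ is the exterior of $B$, and $r=[s_0:s_1]$.
\end{itemize}
In case (P), let $\bar E\supset E$ be the blow-up of $M$ along $B$, with exceptional divisor $Z=B\times S^2$. The map $r$ extends over a tubular neighborhood of $Z$ as a fiber bundle. In case (F), put $\bar E=E$ and $Z=\emptyset$.

Call a Lefschetz fibration \emph{good} if it is unimodular, has a critical point, and its fiber has an $S^2\times S^2$ summand.

\begin{theorem}\label{thm:trace}
Suppose that $x=r^*u$ has infinite order. Then for some $k$ the following holds. Let $T$ be obtained from $E\times[0,1]$ by attaching $k$ three-handles along a trivial link. Then $r$ extends over $T$, constantly along $\partial E\times[0,1]$, to a map that is a good Lefschetz fibration on the other end $E\#k(S^3\times S^3)$.
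\end{theorem}

\begin{proof}
Take a Moore--Postnikov factorization $E\to\cB_E\to BSO\times S^2$ of the stable tangent bundle and $r$, in which the first map is $3$-connected and the fiber of the second has no homotopy in degrees $\ge3$. Let $\cB$ be the fiber of $\cB_E\to S^2$. Over either disk of $S^2$, a $\cB_E$-structure is the same as a $\cB$-structure. The homotopy fiber of $r$ fibers over $E$ with fiber $\Omega S^2$, so it has finite type. Hence $\cB$ and $\cB_E$ have finite $3$-skeleta, and surgery below the middle dimension is available \cite[\S3]{Kr}. All bordisms below are rel boundary.

\smallskip
\emph{Step 1: improving a fiber.} Make $r$ a trivial bundle over $D_\infty$. Its fiber is $\cB$-bordant to a manifold $X$ with a $2$-connected map to $\cB$. Attaching the product of this bordism with $D_\infty$ shows that $E$ is $\cB_E$-bordant to a manifold
\[
E'=W\cup(X\times D_\infty),
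\]
where $W$ maps to $D$. Surger the interior of $W$ so that $W\to\cB$ is $2$-connected. Then $E'\to\cB_E$ is $2$-connected, so $x$ is non-zero on some surface in $E'$. Let $\bar E'$ and $\bar X$ be the closed manifolds obtained by restoring the neighborhood of $Z$. The number $\chi(\bar E')$ is even. We make it zero by connected sums with $S^3\times S^3$ or $S^2\times S^4$ inside $W$.

\smallskip
\emph{Step 2: making $W$ formal.} By a \emph{reduction} we mean a rank $4$ bundle with a stable isomorphism to the tangent bundle. Thomas \cite{Th} proved that a closed connected oriented manifold of dimension $2$ mod $4$ with $\chi=0$ has two independent vector fields. So $\bar E'$ has a reduction $\xi$.

The vertical tangent bundle is another reduction near the $4$-complex $K=Z\cup\bar X$. The space $SO/SO(4)$ is $3$-connected, and its $\pi_4$ is infinite cyclic, generated by $TS^4$. Hence two reductions over $K$ differ by a class in $H^4(K;\Z)$, and their Euler classes differ by twice that class. As $Z\cap\bar X$ is a surface, the reductions agree once their Euler numbers agree on $\bar X$ and on each component of $Z$.

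We can add $2\,\mathrm{PD}[\Sigma]$ to the Euler class of $\xi$ for any embedded oriented surface $\Sigma$. Indeed, near $\Sigma$ the reduction $\xi$ is pulled back from the normal bundle $\nu$. Replace it by the pull-back of the vertical tangent bundle of the sphere bundle $S(\nu\oplus\R)$ under the fiberwise collapse map. This changes the Euler class by $\pm2\,\mathrm{PD}[\Sigma]$, and reversing $\Sigma$ gives the other sign.

A sphere $\{\mathrm{pt}\}\times S^2\subset Z$ has intersection number $-1$ with its component of $Z$. Using these spheres, we match the Euler numbers on $Z$. Using a surface in $E'$ on which $x\ne0$, we then arrange $e(\xi)[\bar X]=\chi(\bar X)+2j$ with $j\ge0$. Stabilize $X$ ambiently $j$ times, inside a small ball of $E'$. The result is a regular fiber of a homotopic map to $S^2$, and still maps $2$-connectedly to $\cB$. We keep the names $X$ and $W$. Now $\xi|_W$ extends the vertical tangent bundle of $\partial W$.

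\smallskip
\emph{Step 3: the disk $D$.} Since $\pi_1X=\pi_1\cB$, there is a loop $t$ in $X$ whose graph in $X\times S^1\subset\partial W$ is null-homotopic under $W\to\cB$. Up to inversion, $t$ is the image of the generator under $\pi_2S^2\to\pi_1\cB$. The first map in the exact sequence $H_2(\cB_E)\to H_2(S^2)\to H_1(\cB)$ is non-zero, so $t$ has finite order in $H_1(X)$.

Surger a parallel copy of the graph inside $W$, extending the $\cB$-structure and $\xi$. The graph now bounds an embedded disk with a neighborhood $D^4\times D$. Over $\partial D$ this is a ball moving in $X$ along a lift $\tilde t$ of $t$ to the oriented frame bundle $\Fr X$. Deform the $\cB$-structure to be independent of the point of $D$, and $\xi$ to be vertical, on $D^4\times D$ and on $\partial X\times D$. The complement of $D^4\times D$ in $W$ is then a formal filling, whose fiber has non-empty boundary.

Let $W_n$ be obtained by stabilizing $n$ times in each ball $D^4\times\{b\}$. Let $V_n$ be the union of $X\times D_\infty$ with the bundle over $\partial D$ of the traces of these stabilizations. The bundle of traces over all of $D$ is a $\cB_E$-bordism from $E'$ to $W_n\cup V_n$. By Proposition~\ref{prop:filling}, $W_n$ is bordant to a Lefschetz filling for all large $n$.

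\smallskip
\emph{Step 4: the disk $D_\infty$.} We prove the same for $V_n$, for infinitely many $n$. Trivialize $\cB_E$ over $D_\infty$, and make the structure on $X\times D_\infty$ independent of the point of $D_\infty$. Remove from $X$ a fixed ball that misses the moving one.

Let $\Conf_n$ be the space of $n$ unordered disjoint oriented parametrized balls in $X$. Its fundamental group is the wreath product $\pi_1(\Fr X)\wr S_n$. Stabilizing in the balls defines a map $\Conf_n\to\cN_n$. Each loop $c$ in $\Conf_n$ has a filling $V(c)$, the union of $X\times D_\infty$ with the bundle of traces along $c$. Our $V_n$ is $V(\tilde t,\dots,\tilde t)$.

The bundle of traces over a surface in $\Conf_n$ is a bordism, and this has two consequences. First, $V(cc')$ is bordant to the fiber sum of $V(c)$ and $V(c')$. So the set $\mathcal L_n$ of classes $c$ for which $V(c)$ is bordant to a Lefschetz filling is closed under products, as well as under conjugation. Second, if $c$ is a product of commutators, then $V(c)$ is bordant to a bundle over a surface, completed by the product of $\partial X$ with a handlebody. This is a formal filling.

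Let $m$ be the order of $\tilde t$ in $H_1(\Fr X)$, which is finite by Step 3. Then $(\tilde t,\dots,\tilde t)\in\pi_1\Conf_m$ is a product of commutators. By Proposition~\ref{prop:filling},
\[
(\underbrace{\tilde t,\dots,\tilde t}_{m},1,\dots,1)\in\mathcal L_n\quad\text{for all large }n.
\]
If $m$ divides $n$, then $(\tilde t,\dots,\tilde t)\in\pi_1\Conf_n$ is a product of $n/m$ conjugates of this element, so it lies in $\mathcal L_n$. Fix such an $n\ge2$, large enough for Step 3. Gluing the two Lefschetz fillings gives a unimodular Lefschetz fibration over $S^2$ with fiber $X_n$ that is $\cB_E$-bordant to $E$.

\smallskip
\emph{Step 5: correcting $\pi_2$.} The kernel of $\pi_2X_n\to\pi_2\cB$ is a finitely generated module, since $\cB$ has finite $3$-skeleton. It is generated by unimodular $(-2)$--spheres. Indeed, by Lemma~\ref{lem:norman} this holds modulo the factors $P_i,Q_i$ of the $n$ summands. If $A_i$ is the antidiagonal in the $i$th summand, then the spheres $A_i$, $A_i\#P_j$ and $A_i\#Q_j$ with $j\ne i$ generate these factors.

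Apply Lemma~\ref{lem:pair} to a finite set of such generators. They are $\cB$-null, so the traces are $\cB_E$-bordisms. We obtain a good Lefschetz fibration $p:E_0\to S^2$, with homotopy fiber $F_0$. By Lemma~\ref{lem:fiber}, $F_0\to\cB$ is an isomorphism on $\pi_1$ and $\pi_2$. By the five lemma, so is $E_0\to\cB_E$.

\smallskip
\emph{Step 6: the bordism.} Let $V$ be a $\cB_E$-bordism from $E$ to $E_0$. As in \cite{Kr}, surger it so that $V\to\cB_E$ is an isomorphism on $\pi_1$ and $\pi_2$. The inclusions of both ends are then isomorphisms on $\pi_1$ and $\pi_2$. Since $\dim V=7$, handle trading \cite{W1} leaves only handles of index $3$ and $4$. The $3$-handles are attached to $E$ along null-homotopic spheres, hence along a trivial link. Together with $E\times[0,1]$ they form $T$.

The other end of $T$ is obtained from $E_0$ by surgery on $2$-spheres. Each of these comes with a null-homotopy of its projection to $S^2$, given by the core of the dual handle, and so defines a class in $\pi_2F_0$. This class dies in $\pi_2\cB$, so it is zero. A vanishing cycle in a regular fiber, with the constant null-homotopy, also represents zero. After an isotopy, the surgeries and the extension of $p$ over their trace are therefore those of Lemma~\ref{lem:pair} for a vanishing cycle in several different fibers. So the map $V\to S^2$ is homotopic on this end of $T$ to a good Lefschetz fibration.
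\end{proof}

\section{Families of circles}\label{sec:circles}

\subsection{Loops of embedded circles}

For a group $\pi$, let $\bar\Lambda(\pi)$ be the quotient of the abelian group $\Z[\pi]$ by $1$ and all $g+g^{-1}$.

Let $\gamma$ be an embedded circle in a $4$-manifold $X$ that represents a central element $t$, and put $\pi=\pi_1X/\langle t\rangle$. Consider a generic disk of maps $S^1\to X$ whose boundary is a loop of embeddings based at $\gamma$. It has finitely many double points. An ordering of the two branches at a double point determines a sign $\epsilon$ and a class $g\in\pi_1X$, that of the subloop from the first branch to the second. Reversing the order replaces $\epsilon g$ by $-\epsilon g^{-1}t$.

We use the following form of Dax's theorem \cite{Da}, given in \cite[\S\S1.1--1.2]{Ko}. There is a homomorphism
\[
\delta:\Z[\pi_1X]\longrightarrow\pi_1(\Emb(S^1,X),\gamma),
\]
trivial on $1$ and on all $g+g^{-1}t$, such that the boundary loop of any such disk is $\delta(\sum\epsilon g)$.

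\begin{lemma}\label{lem:dax}
If $X$ has an $S^2\times S^2$ summand, then $\delta$ factors through $\bar\Lambda(\pi)$.
\end{lemma}

\begin{proof}
It suffices to show that $\delta(g)=\delta(gt)$. This is a case of the commutator computation in \cite{KT}. Let $\beta_P$ be a loop of embeddings that pushes a finger from $\gamma$ to $P$, sweeps it across $P$ and retracts it. Define $\beta_Q$ in the same way, with a finger that starts just after the first one. Running the two motions independently gives a torus of maps with one double point, coming from $P\cap Q$. Hence $[\beta_P,\beta_Q]=\delta(\epsilon g)$, and the fingers can be chosen to give any $g$. Now slide the foot of the second finger back past the first. The class of $\beta_Q$ is unchanged, but the subloop from the first branch to the second gains one turn around $\gamma$. So $[\beta_P,\beta_Q]=\delta(\epsilon gt)$ as well.
\end{proof}

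\subsection{A family dual to a $3$-sphere}

Let $p:E\to S^2$ be a good Lefschetz fibration with fiber $X$, and let $\pi=\pi_1E$. A \emph{circle family} is a map over $S^2$ from a circle bundle to $E$ that avoids the critical points. We consider two cases, each with an embedded circle family $\Gamma_0$.
\begin{itemize}
\item[(a)] The map $p$ has a section. Its normal bundle has a trivial rank $2$ subbundle, and $\Gamma_0\cong S^1\times S^2$ is the boundary of the corresponding small disk bundle.
\item[(b)] $E$ is the exterior of the base locus of a pencil, and $\Gamma_0\cong S^3$ is a linking sphere of the base locus near $\partial E$. The restriction of $p$ to it is the Hopf map.
\end{itemize}
In both cases the circles of $\Gamma_0$ represent a generator $t$ of the kernel of $\pi_1X\to\pi$. In case (a) this kernel is trivial.

\begin{proposition}\label{prop:family}
Let $\Sigma,\Sigma^*\subset E$ be embedded $3$-spheres that meet transversely in one point. Then there is an embedded circle family $\Gamma$ with $\lambda(\Gamma,\Sigma^*)=1$, which has the same underlying circle bundle as $\Gamma_0$ and whose circles represent $t$.
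\end{proposition}

\begin{proof}
\emph{Step 1: realizing a homology class.} Add to $[\Sigma]\in\pi_3E$ a multiple of the composite of the section with the Hopf map in case (a), or a multiple of $\Gamma_0$ in case (b), so that it dies in $\pi_3S^2$. By Lemma~\ref{lem:fiber} the sum comes from a class $c\in\pi_3W$. Write its image in $H_3(\widetilde W,\widetilde X)$ as $\sum c_i\Delta_i$, with $c_i\in\Z[\pi_1X]$. Then $\sum c_iS_i=0$ in $\pi_2X$.

Choose a section of $\Gamma_0$ over $D$ to serve as base point in the fibers. We construct a family of based loops over $D$, constant near $\partial D$ and near the critical values, that sweeps out the class of $c$ in $H_3(\widetilde W)$.

Take a small disk $D'$ of regular values, with disjoint bands attached to it, the $i$th band running once around the $i$th critical value. Outside $D'$ and the bands, use constant loops. On each arc across the $i$th band, let the loops sweep out the parallel transport of a class $y_i\in\pi_2X=\pi_1\Omega X$. By the Picard--Lefschetz formula, this band contributes $\pm\lambda(y_i,S_i)\Delta_i$ to $H_3(\widetilde W,\widetilde X)$. As $S_i$ is unimodular, we can make this $c_i\Delta_i$. The resulting map $\partial D'\to\Omega X$ represents $\pm\sum c_iS_i=0$, so it extends over $D'$. The class swept out agrees with $c$ modulo the image of $H_3(\widetilde X)$. We correct it by changing the extension, using that $\pi_2\Omega X=\pi_3X\to H_3(\widetilde X)$ is onto.

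Concatenate these loops with the circles of $\Gamma_0$ and perturb. We get a generic circle family $\Gamma_1$, equal to $\Gamma_0$ near the singular fibers, whose class in $H_3(\widetilde E)$ is $\Sigma+j\Gamma_0$ for some $j\in\Z$. In case (a), $\Gamma_0$ is null-homologous in $\widetilde E$. In case (b), it has parallel copies disjoint from $\Sigma\cup\Sigma^*$. In either case $\lambda(\Gamma_1,\Sigma^*)=1$, and $\Gamma_1$ is homologous in $\widetilde E$ to a $3$-sphere embedded in $E$.

\smallskip
\emph{Step 2: counting double points.} Wall's self-intersection number \cite[Chapter 5]{W2} gives a map $\mu:\pi_3E\to\bar\Lambda(\pi)$ with $\mu(a+b)=\mu(a)+\mu(b)+\lambda(a,b)$. It depends only on the class in $H_3(\widetilde E)$. Indeed, the kernel of the Hurewicz map is generated by composites of the Hopf map with elements of $\pi_2E$. Each such class is represented in a neighborhood of an embedded $2$-sphere, where all double points have trivial group element.

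In case (b), $\Gamma_1$ is an immersed sphere. In case (a), we make it one by ambient surgery along an embedded disk bounded by one of its circles. The interior of the disk misses $\Gamma_1$ by general position, and there is no framing obstruction since $\pi_1V_2(\R^4)=0$. This changes neither the double points nor the homology class. So the double points of $\Gamma_1$ sum to zero in $\bar\Lambda(\pi)$.

\smallskip
\emph{Step 3: removing them.} The double points of $\Gamma_1$ are those of its circles. Choose a disk of regular values over which they all lie. By Lemma~\ref{lem:dax}, the family over the boundary of this disk extends over it by embedded circles. This defines $\Gamma$.

The difference $\Gamma-\Gamma_1$ is homologous to a $3$-cycle in the preimage $\widehat X\subset\widetilde E$ of a fiber. Its intersection number with a lift of $\Sigma^*$ is its intersection number in $\widehat X$ with a $1$-cycle. But $\pi_1\widehat X=\langle t\rangle$ is trivial in case (a) and is carried by $\partial\widehat X$ in case (b). So this number is zero, and $\lambda(\Gamma,\Sigma^*)=1$.
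\end{proof}

\subsection{Surgery along the family}

\begin{lemma}\label{lem:handle}
Let $\Gamma$ be as in Proposition~\ref{prop:family}.
\begin{enumerate}
\item In case (a), one can attach a $4$-handle to $E\times[0,1]$ along a sphere homologous to $\Gamma$ in $\widetilde E$, and extend $p$ over it, so that the new end is a good Lefschetz fibration.
\item In case (b), let $M$ be the closed manifold that carries the pencil. One can attach a $4$-handle to $M\times[0,1]$ along $\Gamma$ so that the new end carries a pencil which is good on the exterior of its base locus. The base locus gains one $2$-sphere, and the classes dual to the two fibers are restrictions of a single class on the cobordism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normal bundle of $\Gamma=S^1\times S^2$ is the pull-back of a bundle $\R\oplus L$ on $S^2$, where $L$ is a complex line bundle. The circles are null-homotopic. After rotating $L$ once along them if necessary, this identification frames them so that surgery is a stabilization. Attach $D^2\times D(\R\oplus L)$ along a neighborhood of $\Gamma$, compatibly with the maps to $S^2$. The new end is a good Lefschetz fibration with fiber $X\#(S^2\times S^2)$.

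The piece attached consists of a $2$-handle over $D_\infty$ and a $4$-handle over $D$. Apply Lemma~\ref{lem:pair} to the antidiagonal of the new summand, in a fiber over the interior of $D_\infty$. This adds a $3$-handle whose attaching sphere misses the $4$-handle and meets the belt sphere of the $2$-handle once. These two handles cancel, and only the $4$-handle remains. The relative $H_4$ of the universal cover is generated by the core $D^2\times S^2$, so the attaching sphere is homologous to $\Gamma$.

(2) The sphere $\Gamma$ has a neighborhood $S^3\times D^3$ on which $p$ is the Hopf map of the first factor. Surgery replaces it by $D^4\times S^2$. Extend $p$ by $[z_1:z_2]$ on the first factor, with new base locus $\{0\}\times S^2$. The new fiber in the exterior is the complement of a circle in $X$. Its fundamental group is unchanged, and the vanishing cycles, their algebraic duals and an $S^2\times S^2$ summand all avoid the circle by general position. So the fibration is good. The old fiber class extends over the $4$-handle, and the extension restricts to $p^*u$ off the new base locus. This identifies it with the new fiber class, since removing a surface does not change $H^2$.
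\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
A map with a section is onto on $\pi_2$. Conversely, suppose $r$ is onto on $\pi_2$. Then $r^*u$ has infinite order. Take $T$ as in Theorem~\ref{thm:trace}, with $k$ minimal. The Lefschetz fibration on the upper end is onto on $\pi_2$, so it has a section by Lemma~\ref{lem:fiber}.

Suppose $k>0$, and let $\Sigma^*$ be the belt sphere of the last $3$-handle. This handle is trivially attached, so some embedded $3$-sphere $\Sigma$ meets $\Sigma^*$ once. By Proposition~\ref{prop:family} and Lemma~\ref{lem:handle}(1), we can attach a $4$-handle whose attaching sphere has equivariant intersection number $1$ with $\Sigma^*$, so that the new end is again a good Lefschetz fibration. By the Whitney trick in dimension six, this handle cancels the last $3$-handle. This contradicts minimality. So $T=E\times[0,1]$, and the map on $T$ is the required homotopy.
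\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
The exterior $E$ of a surface in $M$ has $H^2(E;\Z)=H^2(M;\Z)$. Necessity therefore follows from Proposition~\ref{prop:obstruction}.

Suppose $h$ has infinite order. Choose two generic sections, with a common zero, of a line bundle with first Chern class $h$. Apply Theorem~\ref{thm:trace} in case (P) and restore the neighborhood of $B$. We get a cobordism consisting of $M\times[0,1]$ and $k$ trivial $3$-handles. Its upper end has a pencil that is good on the exterior of the base locus, with fiber dual to the extension of $h$.

If $k>0$, choose $\Sigma$ and $\Sigma^*$ as in the previous proof. They miss the base locus by general position. Proposition~\ref{prop:family}, Lemma~\ref{lem:handle}(2) and the Whitney trick give a cobordism of the same kind with $k-1$ handles. By induction we obtain the pencil on $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
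In a chart with coordinates $(v,w)\in\R^3\times\R^3$, put $s_0=|v|^2+|w|^2-1+iw_1$ and $s_1=w_2+iw_3$. These functions vanish together transversely along an unknotted sphere. Since $\operatorname{Re}s_0>0$ outside the unit ball, they extend to $M$ with no other common zeros. The map $[s_0:s_1]$ on the blow-up has degree one on an exceptional sphere, so Theorem~\ref{thm:section} applies. For $M\#(S^2\times S^4)$, collapse $M$ and project to $S^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Connected sum with $S^3\times S^3$ does not change the even cohomology ring. So the second condition implies the first, by Proposition~\ref{prop:obstruction} and $u^2=0$.

Conversely, the rationalization of $S^2$ is the homotopy fiber of the squaring map $K(\Q,2)\to K(\Q,4)$. It is also a telescope of self-maps of $S^2$. Since $E$ is compact, a non-zero multiple of $x$ is therefore pulled back by a map $E\to S^2$. Theorem~\ref{thm:trace} gives a fibration for some $k$. Applying Lemma~\ref{lem:pair} to a vanishing cycle increases $k$ by one.
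\end{proof}

\begin{remark}\label{rem:control}
The proofs give some control of the fiber and of the base locus. In Theorem~\ref{thm:section}, suppose $r$ has a regular fiber $X$ that maps $2$-connectedly to the homotopy fiber. Then Step 1 of Section~\ref{sec:stable} leaves $X$ alone, and the Lefschetz fibration has fiber $X\#n(S^2\times S^2)$ for some $n$. In Theorem~\ref{thm:pencil}, the base locus consists of the chosen surface $B$ and some $2$-spheres. If $h$ takes the value $1$ on $\pi_2M$, we can use case (a) in place of case (b), and the base locus is exactly $B$.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{example}
The manifold $M\#\CP^3$ has a pencil with critical points for every closed connected oriented $6$-manifold $M$. For $M=S^1\times SU(3)/SO(3)$ it is not spin-c, and so has no almost complex structure. The manifold $S^2\times S^4$ has such a pencil in every non-zero class, although all cup products of classes of degree two vanish.
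\end{example}

\begin{example}
Neither $S^6$ nor $\CP^3$ admits a Lefschetz fibration over $S^2$, so some modification of $M$ is needed in Corollary~\ref{cor:blowup}. Indeed, $p^*u$ has square zero and so vanishes. By Proposition~\ref{prop:obstruction}, $p$ would be a bundle. Its proof gives $H_2(X;\C_\phi)=0$ for a non-trivial character $\phi$. Hence $\chi(E)=2\chi(X)\le0$, which is false.
\end{example}

\begin{example}
A closed simply connected $6$-manifold admits a Lefschetz fibration over $S^2$ with simply connected fibers if and only if some primitive class in $H_4$ is represented by an oriented submanifold with trivial normal bundle. The Pontryagin--Thom map of such a submanifold is onto on $\pi_2$, so Theorem~\ref{thm:section} and Lemma~\ref{lem:fiber} give the fibration. Conversely, if the fiber is simply connected then $p$ is onto on $\pi_2$, so the fiber itself is such a submanifold.
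\end{example}

\end{document}
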